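# Manin's conjecture for split symmetric varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Manin's conjecture, with Peyre's constant and equidistribution, for every smooth projective split symmetric variety over $\mathbb Q$. This includes the varieties of complete quadrics and all smooth projective bi-equivariant compactifications of split reductive groups. The proof covers a larger class of spherical varieties. For every smooth projective split spherical variety, it gives upper and lower bounds of the conjectured order.

## 1. Introduction

### 1.1. Results

Let $G$ be a split connected reductive group over $\mathbb Q$, with Borel subgroup $B=TN$. Let $X$ be a smooth projective geometrically integral $G$-variety of positive dimension. Assume that $X$ is *spherical*, meaning that $B$ has an open orbit $X^\circ$.

The complement of $X^\circ$ is a union of prime divisors $D_1,\dots,D_n$. We call $X$ *split* if these are all geometrically irreducible. We call $X$ *symmetric* if, over $\overline{\mathbb Q}$, the stabiliser of a general point contains $(G^\theta)^\circ$ for some involution $\theta$ of $G$.

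Fix an adelic metric on the anticanonical bundle. It defines a height $H$ and measures $\tau_v$ on $X(\mathbb Q_v)$. Put $b=\operatorname{rk}\operatorname{Pic}X$ and
$$\tau=\tau_\infty\times\prod_p(1-1/p)^b\tau_p,\qquad \alpha(X)=\frac1{(b-1)!}\int_{\operatorname{Eff}(X)^\vee}e^{\langle K_X,\lambda\rangle}\,d\lambda .$$
Manin's conjecture, as refined by Peyre [FMT, P1, P2], predicts that outside a thin set the number of rational points of height at most $R$ is asymptotic to $\alpha(X)\tau(X(\mathbb A))\,R(\log R)^{b-1}$.

The $D_i$ that are not $G$-stable are called *colours*. A simple root *moves* a colour if the corresponding minimal parabolic subgroup does not preserve it. Consider the following condition.

> **(S)** Whenever two colours are moved by the same simple root, every $B$-semi-invariant rational function has the same order along both.

**Theorem 1.** *Let $X$ be a smooth projective split spherical variety over $\mathbb Q$, and let $Z\subset X(\mathbb Q)$ be the explicit thin set of §2.3. Let $R\to\infty$.*

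*(a) We have $\#\{x\in X(\mathbb Q)\setminus Z: H(x)\le R\}\asymp R(\log R)^{b-1}$.*

*(b) If (S) holds, then for every continuous function $\varphi$ on $X(\mathbb A)$,*
$$\frac1{R(\log R)^{b-1}}\sum_{x\in X(\mathbb Q)\setminus Z,\ H(x)\le R}\varphi(x)\longrightarrow\alpha(X)\int\varphi\,d\tau .$$

**Corollary 2.** *The conclusion of Theorem 1(b) holds for:*

1. *every smooth projective split symmetric variety;*
2. *every smooth projective bi-equivariant compactification of a split connected reductive group;*
3. *every smooth projective horospherical $G$-variety.*

*In cases 2 and 3 one may count all rational points of the open orbit.*

For example, take the variety of complete quadrics in $k\ge3$ variables. For a symmetric $k\times k$ matrix $Q$, let $d_0=1,d_1,\dots,d_k$ be its leading principal minors, and let $h$ be the usual projective height. Consider the primitive integral $Q$, up to sign, for which no $-d_{j-1}d_{j+1}$ is a square and
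$$h(Q)\,h(\wedge^{k-1}Q)\prod_{j=1}^{k-1}h(\wedge^jQ)\le R .$$
Their number is asymptotic to Peyre's constant times $R(\log R)^{k-2}$.

### 1.2. Previous results

Among spherical varieties, the conjecture is known for:

- flag varieties (Franke–Manin–Tschinkel [FMT]);
- toric varieties (Batyrev–Tschinkel [BT]) and toric bundles over flag varieties (Strauch–Tschinkel [ST]);
- wonderful compactifications of adjoint semisimple groups (Shalika–Takloo-Bighash–Tschinkel [STT], Gorodnik–Maucourant–Oh [GMO]);
- smooth spherical Fano threefolds and further examples of semisimple rank one (Blomer–Brüdern–Derenthal–Gagliardi [B1, B2]);
- some individual varieties, such as $\operatorname{Hilb}^2\mathbb P^2$, where a Zariski dense thin set must be removed (Le Rudulier [LR]).

For symmetric varieties, the most general result I know is due to Gorodnik and Oh [GO]. They assume that $G$ is semisimple, that the stabiliser is semisimple and maximal connected, and that the open orbit has only finitely many rational orbits. They obtain the order of magnitude, and an asymptotic formula when $G$ is simply connected. They call the finiteness assumption "perhaps the most unsatisfying" one. It fails for quadrics.

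Corollary 2 needs none of these assumptions. To my knowledge, Theorem 1(a) is also the first sharp bound for general split spherical varieties. We do not assume that $X$ is Fano. For arbitrary rational varieties with big anticanonical class the conjecture is false [LT].

Unlike several of the results above, ours are restricted to split varieties over $\mathbb Q$ and anticanonical heights, and they have no error term. When (S) fails, we obtain Peyre's constant only on average (Proposition 8).

### 1.3. Method

Kotsovolis and Woo [KW] count matrices of prime determinant by slicing along the level sets of the determinant. Equidistribution of Linnik type replaces each level by a product of local densities. They sum these over the levels in a compact cone and discard the remainder by an upper bound.

We follow this scheme, using all $B$-semi-invariants at once in place of the determinant. The level sets are then orbits of a unipotent group. We sum their densities in §§3–5, using Heath-Brown's method of linked variables [HB]. In §6 we prove the required equidistribution, on average over the levels. That proof combines Hooley's idea that many prime factors force equidistribution [Ho] with Furstenberg's treatment of compact group extensions [Fu].

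## 2. Geometry

### 2.1. The level sets

Let $\Lambda$ be the lattice of characters $\chi$ of $B$ for which there is a nonzero rational function $F_\chi$ with $F_\chi(gx)=\chi(g)F_\chi(x)$. Equivalently, $\chi$ is trivial on the stabiliser $B_x$ of a point $x\in X^\circ$. Choose the $F_\chi$ over $\mathbb Q$, multiplicatively in $\chi$. They define a $B$-equivariant map
$$\pi:X^\circ\to A,$$
where $A$ is the split torus with character group $\Lambda$. Put $r=\dim A$.

Let $P\supset B$ be the stabiliser of $X^\circ$, and let $U$ be its unipotent radical. The local structure theorem [BLV; Ti, §4] says that $\pi$ is a $U$-torsor and that the $F_\chi$ are $P$-semi-invariant. Since $A$ is affine, $X^\circ\cong U\times A$ over $\mathbb Q$. Thus $X$ is rational and $\operatorname{Pic}X$ is torsion-free.

Define cocharacters $\rho_i$ of $A$ by $\langle\rho_i,\chi\rangle=\operatorname{ord}_{D_i}F_\chi$. The sequence
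$$0\to\Lambda\to\mathbb Z^n\to\operatorname{Pic}X\to0$$
is exact. Hence $b=n-r$, and $\rho(y)=\prod_i\rho_i(y_i)$ is a split surjection $\mathbb G_m^n\to A$. We also write $\rho$ for the induced linear map $\mathbb R^n\to\mathbb R^r$.

By Lie–Kolchin, every effective divisor is equivalent to an effective $B$-stable one. So $\operatorname{Eff}(X)^\vee=\mathbb R_{\ge0}^n\cap\ker\rho$. This cone contains a vector with all coordinates positive, namely the class of a complete intersection curve.

Put $\omega=du\wedge d^\times a$. Up to a constant, $\omega^{-1}$ is the wedge of the vector fields given by a basis of $\operatorname{Lie}U$ and by lifts to $\operatorname{Lie}T$ of a basis of $\operatorname{Lie}A$. These fields are regular on $X$ and tangent to each $D_i$. Therefore
$$\operatorname{div}\omega=-\sum m_iD_i,\qquad m_i\ge1 .$$
On $X^\circ(\mathbb Q_v)$ put $H_v=\|\omega^{-1}\|_v^{-1}$, which is bounded below by a positive constant. Then $H=\prod_vH_v$ and $\tau_v=H_v^{-1}|\omega|_v$.

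### 2.2. Simple roots

We recall a standard trichotomy [Kn], arguing over $\overline{\mathbb Q}$. Let $\alpha$ be a simple root, with minimal parabolic $P_\alpha\supset B$ and root homomorphism $\mathrm{SL}_2\to P_\alpha$. Identify $P_\alpha/B$ with $\mathbb P^1$ so that $\mathrm{SL}_2$ acts by Möbius maps and $B$ fixes $\infty$. Then $t\in T$ acts by $\zeta\mapsto\alpha(t)\zeta$, and $u\in N$ acts by $\zeta\mapsto\zeta+\ell_\alpha(u)$ for a homomorphism $\ell_\alpha:N\to\mathbb G_a$.

Suppose that $\alpha$ is a root of $U$, that is, $P_\alpha\not\subset P$. For $x$ in the open set $X_\alpha=P_\alpha X^\circ$, put
$$\Sigma(x)=\{gB\in\mathbb P^1:g^{-1}x\notin X^\circ\}.$$
This set is finite and nonempty. Its complement is one orbit of the stabiliser of $x$ in $P_\alpha$, so $\Sigma(x)$ has at most two points.

Thus $\Sigma$ is an equivariant map from $X_\alpha$ onto $\mathbb P^1$, or onto the variety of unordered pairs of distinct points. It is defined over $\mathbb Q$, and it is smooth by homogeneity. The set $X_\alpha\setminus X^\circ$ is the preimage of the smooth divisor $\{\infty\in\Sigma\}$. Its components correspond both to the colours moved by $\alpha$ and to the orbits of the stabiliser on $\Sigma(x)$. Every colour arises in this way for some $\alpha$.

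For $x\in X^\circ$ write $\Sigma(x)=\{\zeta_j\}$. There are three types of root.

- **Type U:** one point and one colour.
- **Type T:** two points and two colours. Here $B_x$ fixes both points, so $\alpha(B_x)=1$ and $\alpha\in\Lambda$.
- **Type N:** two points and one colour. Here some element of $B_x$ swaps the points, so $\alpha(B_x)=\{\pm1\}$. Thus $2\alpha\in\Lambda$ and $\alpha\notin\Lambda$.

Let $D^{(j)}$ be the colour corresponding to $\zeta_j$. For $g\in\mathrm{SL}_2$ with bottom row $(c,d)$,
$$F_\chi(gx)=F_\chi(x)\prod_j(c\zeta_j+d)^{\operatorname{ord}_{D^{(j)}}F_\chi}. \tag{1}$$
Indeed, both sides have the same divisor on $\mathrm{SL}_2$ and agree at $g=1$.

Apply the same argument to $g^*\omega/\omega$ and take $g$ diagonal. This gives $\sum_jm_{D^{(j)}}=\langle\kappa,\alpha^\vee\rangle$, where $\kappa$ is the sum of the roots of $U$. In type T, the root $\alpha\in\Lambda$ is a character of $P$, so it is orthogonal to the roots of the Levi subgroup. Then $\langle\kappa,\alpha^\vee\rangle=2$, and hence
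$$m_i=1\quad\text{for both colours of a root of type T.} \tag{2}$$

### 2.3. The thin set

Let $I_0$ be the set of $i$ such that $D_i$ is the colour of a root of type N. For each $i\in I_0$ fix such a root $\alpha_i$, and put
$$\Delta_i=(\zeta_1-\zeta_2)^2 .$$
This is a rational constant times $F_{2\alpha_i}$, so it is a function on $A$.

Call $a\in A(\mathbb Q)$ *exceptional* if some $\Delta_i(a)$ is a square. Let $Z$ consist of the rational points outside $X^\circ$ and those with $\pi(x)$ exceptional. It is thin because $\alpha_i\notin\Lambda$, and it is stable under $U(\mathbb Q)$.

Let $c_{ij}\in\{0,1\}$ be the parity of $\operatorname{ord}_{D_j}\Delta_i$. Along $D_i$, the function $\zeta_1+\zeta_2$ has a simple pole and $\zeta_1\zeta_2$ has at most a simple pole. Therefore
$$\Delta_i/(\zeta_1+\zeta_2)^2\ \text{ restricts to }1\text{ on }D_i. \tag{3}$$
In particular $c_{ii}=0$. No row of $(c_{ij})$ is zero, since $2\alpha_i\notin2\Lambda$ and the $\rho_j$ generate the dual of $\Lambda$.

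**Lemma 3.** *Let $\emptyset\ne I\subset I_0$. Then either $c_{ij}=1$ for some $i\in I$ and $j\notin I$, or $c_{ij}\ne c_{ji}$ for some $i,j\in I$.*

*Proof.* Suppose not, and work over $\mathbb C$. Let $\mathcal T\to X$ be the universal torsor. Since $X$ is smooth, projective and rational, it is simply connected and $H_2(X,\mathbb Z)=(\operatorname{Pic}X)^\vee$; there is no torsion by [AM]. The homotopy sequence gives $\pi_1(\mathcal T)=\pi_2(\mathcal T)=0$. Hence $H^2(\mathcal T,\mathbb Z/2)=0$, and so $\operatorname{Br}(\mathcal T)[2]=0$.

The preimage of $D_j$ is the divisor of a regular function $y_j$. We have $\mathcal T|_{X^\circ}\cong U\times\mathbb G_m^n$, with the $y_j$ as coordinates on the second factor. Consider the sum of quaternion algebras
$$\mathcal A=\sum_{i<j\text{ in }I}c_{ij}\,(y_i,y_j).$$
By our supposition, its residue along $y_i=0$, for $i\in I$, is $\prod_{j=1}^ny_j^{c_{ij}}$. This equals $y_i^2\Delta_i$ up to squares, so it is trivial by (3). There are no other residues. By purity, $\mathcal A\in\operatorname{Br}(\mathcal T)[2]=0$.

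On the other hand, $\mathcal A\neq0$ over $\mathbb C(y_1,\dots,y_n)$, where the same residue is a nonsquare monomial. It remains nonzero over the purely transcendental extension $\mathbb C(\mathcal T)$. This is a contradiction. ∎

### 2.4. The level sets near a divisor

Let $E_i$ be the normal bundle of $D_i$ with its zero section removed, taken over the locus where $\sum D_j$ is smooth. The leading terms $\bar F_\chi$ of the $F_\chi$ define a $B$-equivariant map $\pi_i:E_i\to A$.

**Lemma 4.** *If $i\notin I_0$, the geometric fibres of $\pi_i$ are irreducible. If $i\in I_0$, they have two components, distinguished by the value of a $\mathbb Q$-rational square root of $\Delta_i\circ\pi_i$.*

*Proof.* Work over $\overline{\mathbb Q}$. Let $A'$ be the normalisation of $A$ in the function field of $E_i$. It is finite over $A$ and homogeneous under $B$, with $N$ acting trivially. So it is a quotient of $T$, with a character lattice $\Lambda'\supset\Lambda$ of finite index. The general fibre of $E_i\to A'$ is irreducible, and by homogeneity so is every fibre.

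For $i\in I_0$, the leading term of $\zeta_1+\zeta_2$ is the required square root, by (3). It therefore suffices to show that $\Lambda'=\Lambda$ for $i\notin I_0$, and that $\Lambda'\subset\Lambda+\mathbb Z\alpha_i$ for $i\in I_0$.

Let $\chi'\in\Lambda'$, and let $\Phi$ be a unit on $E_i$ of weight $\chi'$, pulled back from $A'$. Some power of $\Phi$ is a constant multiple of some $\bar F_\chi$. So $\Phi$ is homogeneous of integer degree $k=\langle\rho_i,\chi'\rangle$ on the normal lines.

*Suppose that $D_i$ is $G$-stable.* View $\Phi$ as a rational section of $\mathcal O(-kD_i)|_{D_i}$. Let $\mathcal L$ be a high power of an ample $G$-linearised bundle. By Lie–Kolchin there is a nonzero $B$-eigensection $s$ of $\mathcal L|_{D_i}$ such that $s\Phi$ is regular. By Serre vanishing and complete reducibility, $s$ and $s\Phi$ lift to $B$-eigensections of $\mathcal L$ and $\mathcal L(-kD_i)$. Their quotient shows that $\chi'\in\Lambda$.

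*Suppose that $D_i$ is a colour of a root $\alpha$ of type T or N.* Let $x\in X^\circ$, and let $h\in B_x$ satisfy $\alpha(h)=1$. Then $h$ acts trivially on $\mathbb P^1$. Choose $g\in P_\alpha$ with $gx\in D_i$. The element $h'=ghg^{-1}$ lies in $B$ and has the same image in $T$ as $h$. It fixes $gx$. It acts trivially on the normal line there, because $D_i$ has a local equation pulled back by $\Sigma$. Hence $\chi'(h)=\chi'(h')=1$. This gives $\chi'\in\Lambda$ in type T and $\chi'\in\Lambda+\mathbb Z\alpha$ in type N.

*Suppose that $D_i$ is the colour of a root $\alpha$ of type U.* Choose $x\in X^\circ$ with $\Sigma(x)=\{0\}$, and let $s\in\mathrm{SL}_2$ be the Weyl element. For $h\in B_x$, the element $h'=shs^{-1}\in B$ fixes $sx\in D_i$ and multiplies the local equation $1/\zeta$ by $\alpha(h)$. Thus
$$\alpha(h)^k=\chi'(h')=\chi'(h)\,\alpha(h)^{-\langle\chi',\alpha^\vee\rangle}.$$
Taking $g$ diagonal in (1) gives $\langle\chi',\alpha^\vee\rangle=-k$. So $\chi'(h)=1$, and $\chi'\in\Lambda$. ∎

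## 3. Local densities

Let $S\supset\{\infty,2\}$ be a finite set of places. We take it large enough that the objects and properties above spread out over $\mathbb Z[1/S]$, and that the metric comes from the model outside $S$. We may enlarge $S$ at will. Give $U$ its Chevalley integral structure, so that $U(\mathbb Z_p)$ and $U(\mathbb A)/U(\mathbb Q)$ have volume $1$.

For $p\notin S$ and $k\in\mathbb Z_{\ge0}^n$, let $X_p(k)\subset X^\circ(\mathbb Q_p)$ be the set of points meeting each $D_i$ with multiplicity $k_i$. Write $|k|=\sum k_i$. On $X_p(k)$ we have $H_p=p^{m\cdot k}$ and $\pi(x)\in\rho(p^k)A(\mathbb Z_p)$. For $a$ in this coset, put
$$w_p(k,a)=\int_{X_p(k)\cap\pi^{-1}(a)}H_p^{-1}\,du .$$
For $i\notin I_0$ put $\epsilon_{i,p}=0$. For $i\in I_0$, put $\epsilon_{i,p}(a)=1$ if $\Delta_i(a)$ is a square in $\mathbb Q_p$, and $\epsilon_{i,p}(a)=-1$ otherwise.

**Lemma 5.** *The function $w_p(k,\cdot)$ is invariant under $A(1+p\mathbb Z_p)$ and has mean $(1-1/p)^{-r}\tau_p(X_p(k))$. Moreover, with $\mathbf e_i$ the standard basis vectors,*
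$$w_p(0,a)=1,\qquad w_p(\mathbf e_i,a)=\frac{1+\epsilon_{i,p}(a)}p+O(p^{-3/2}),\qquad\sum_{|k|\ge2}\sup_aw_p(k,a)\ll p^{-2}.$$

*Proof.* The formulas for the mean and for $k=0$ are immediate. The function is invariant under the image of $T(\mathbb Z_p)$, which has bounded index in $A(\mathbb Z_p)$ and contains $A(1+p\mathbb Z_p)$. More generally, a $T(\mathbb Z_p)$-stable subset of $X_p(k)$ contributes at most a constant times its $\tau_p$-measure to $w_p(k,a)$.

The points reducing to the singular locus of $\sum D_j$ have measure $O(p^{-2})$. So do the remaining points with $|k|\ge2$. This proves the last estimate.

The points of $X_p(\mathbf e_i)$ reducing to the smooth locus map to $E_i(\mathbb F_p)$: record the reduction of $x$, and the value modulo $p$ of $p^{-1}$ times a local equation of $D_i$. Each fibre of this map has measure $p^{-\dim X-1}$. Under it, $\rho_i(p)^{-1}\pi$ reduces to $\pi_i$. If $\bar a$ is the reduction of $\rho_i(p)^{-1}a$, we get
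$$w_p(\mathbf e_i,a)=p^{r-\dim X-1}\,\#\pi_i^{-1}(\bar a)(\mathbb F_p)+O(p^{-2}).$$
Now apply Lemma 4 and the Lang–Weil estimate. ∎

Each $\epsilon_{i,p}$ has mean zero, because $2\alpha_i\notin2\Lambda$. Hence $\tau_p(X(\mathbb Q_p))=1+b/p+O(p^{-3/2})$, and
$$\mathfrak S=\prod_{p\notin S}(1-1/p)^b\,\tau_p(X(\mathbb Q_p))$$
converges to a positive number.

## 4. Summing the densities

For vectors, write $\Pi(y)=y_1\cdots y_n$. Products and inequalities of vectors are taken coordinatewise.

### 4.1. A character sum

Let $M$ be a positive multiple of $8$, and let $s_i$ ($i\in I_0$) be squarefree integers, of either sign, dividing $M$. For $z\in\mathbb N^n$ put $\delta_i(z)=s_i\prod_jz_j^{c_{ij}}$. If $\Pi(z)$ is squarefree and coprime to $M$, and no $\delta_i(z)$ equals $1$, put
$$\vartheta(z)=\prod_{i\in I_0}\ \sum_{e\mid z_i}\Big(\frac{\delta_i(z)}e\Big)\ \ge0 .$$
Otherwise put $\vartheta(z)=0$.

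**Lemma 6.** *(a) For $Y\in[1,\infty)^n$ we have $\sum_{z\le Y}\vartheta(z)\ll_n M^{1/4}\Pi(Y)$.*

*(b) Fix $M$ and $z^0\in((\mathbb Z/M)^\times)^n$. As $\min Y_i\to\infty$,*
$$\frac1{\Pi(Y)}\sum_{z\le Y,\ z\equiv z^0\ (M)}\vartheta(z)\longrightarrow M^{-n}\prod_{p\nmid M}(1-1/p)^n(1+n/p).$$

*Proof.* We allow a twist $\prod\psi_j(z_j)$ by Dirichlet characters modulo $M$. Write $z_i=e_if_i$ for $i\in I_0$, and $z_j=f_j$ otherwise. Restrict each variable $x$ among the $e_i,f_j$ to $[V_x,2V_x)$, with $V_x\in\{1,2,4,\dots\}$. Let $\mathcal S$ be the sum over such a box, and put $V=\prod V_x$.

The condition $\delta_i(z)=1$ says that $s_i=1$ and that certain variables equal $1$. It therefore holds on whole boxes, which we discard.

Expand the Jacobi symbols multiplicatively. Call two variables $x,x'$ *linked* if exactly one of $(\frac x{x'})$ and $(\frac{x'}x)$ occurs. Thus $e_i$ and $f_j$ are linked when $c_{ij}=1$, and $e_i$ and $e_j$ are linked when $c_{ij}\ne c_{ji}$.

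*Two estimates.* By [HB, Lemma 4], a bilinear form in the Jacobi symbol, with bounded coefficients supported on odd squarefree integers of sizes $V_1$ and $V_2$, is $O(V_1V_2\min(V_1,V_2)^{-1/32})$. Linked variables have different indices, so the conditions $z\le Y$ do not couple them. Their coprimality is enforced by the symbol. Hence
$$\mathcal S\ll V\min(V_x,V_{x'})^{-1/32}\qquad\text{if $x,x'$ are linked.} \tag{4}$$

Next let $\chi$ be a nonprincipal character modulo $\mathfrak q$, let $J\subset[1,2V_x)$ be an interval, and let $v\in\mathbb N$. By Möbius inversion and the bound $[d^2,d']\ge d^{3/2}d'^{1/4}$,
$$\sum_{x\in J,\ (x,v)=1}\mu^2(x)\chi(x)\ll\sum_{d\ge1}\sum_{d'\mid v}\min\Big(\mathfrak q,\frac{V_x}{[d^2,d']}\Big)\ll\mathfrak q^{1/4}V_x^{3/4}\sum_{d'\mid v}d'^{-3/16}. \tag{5}$$
We shall take $v$ to be the product of the other variables. The last sum is submultiplicative in $v$, so it has bounded mean on every box.

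*Proof of (a).* Fix $i\in I_0$ and put $K_i=\min(V_{e_i},V_{f_i})$. We claim that
$$\mathcal S\ll M^{1/4}VK_i^{-\eta},\qquad\eta=1/(128n). \tag{6}$$
If some $x$ linked to $e_i$ or $f_i$ has $V_x\ge K_i^{1/(4n)}$, this follows from (4).

Otherwise, fix all variables except $e_i$ and $f_i$. Apart from the squarefree and coprimality conditions, the summand is a constant times $\chi_1(f_i)\,(\chi_1\chi_2)(e_i)$, where
$$\chi_1=\psi_i\prod_{j\in I_0,\ c_{ji}=1}\Big(\frac{\cdot}{e_j}\Big),\qquad\chi_2=\Big(\frac{\delta_i(z)}{\cdot}\Big).$$
Every variable occurring in these characters is linked to $e_i$ or to $f_i$. So they have a common modulus $\ll MK_i^{1/2}$. Since $\delta_i(z)\ne1$ is squarefree, $\chi_2$ is nonprincipal. Hence one of $\chi_1$ and $\chi_1\chi_2$ is nonprincipal. Applying (5) to the corresponding variable proves (6).

For given values of all the $K_i$, the sum of $V$ over the boxes meeting $z\le Y$ is $O(\Pi(Y))$. By (6), the boxes with $\max K_i\ge K$ therefore contribute
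$$O\big(M^{1/4}K^{-\eta/2}\,\Pi(Y)\big). \tag{7}$$
Taking $K=1$ proves (a). If $I_0$ is empty, (a) is trivial.

*Proof of (b).* By (7), we may fix a large $K$ and assume that all $K_i<K$. These boxes have total volume $O_K(\Pi(Y))$. Those meeting some region $z_i\le\sqrt{Y_i}$ contribute $o(\Pi(Y))$. In each remaining box, every $z_i$ has exactly one *long* factor, whose size tends to infinity, and the other variables are bounded.

Let $I$ be the set of $i$ for which $e_i$ is long. If $I\ne\emptyset$, Lemma 3 gives two linked long variables. Then $\mathcal S=o(V)$ by (4).

Suppose that $I=\emptyset$ and some $e_i>1$. Choose $j$ with $c_{ij}=1$. The character of the long variable $f_j$ is $\psi_j\prod_{l:\,c_{lj}=1}(\frac{\cdot}{e_l})$. It has bounded modulus. It is nonprincipal because $\prod e_l$ is squarefree and coprime to $M$. So $\mathcal S=o(V)$ by (5).

Only the terms with all $e_i=1$ remain. After summing over the $\psi_j$, they count the $z\equiv z^0$ with $\Pi(z)$ squarefree. The elementary squarefree sieve gives the stated density. Finally let $K\to\infty$. ∎

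### 4.2. The mean value

Let $a_0\in A(\mathbb Z[1/S])$. For $y\in(\mathbb Z_p\setminus0)^n$ with valuation vector $k$, put
$$W_p(y)=p^{|k|}w_p(k,a_0\rho(y)).$$
For $y\in\mathbb N^n$ coprime to $S$, put $W(a_0,y)=\prod_{p\notin S}W_p(y)$ if $a_0\rho(y)$ is not exceptional. In all other cases put $W(a_0,y)=0$.

**Proposition 7.** *(a) We have $\sum_{y\le Y}W(a_0,y)\ll_S\Pi(Y)$, uniformly in $a_0$ and $Y\in[1,\infty)^n$.*

*(b) Let $Q$ be a multiple of $8$ whose prime factors are exactly the primes of $S$. Fix $a_0$ and $y^0\in((\mathbb Z/Q)^\times)^n$. As $\min Y_i\to\infty$,*
$$\frac1{\Pi(Y)}\sum_{y\le Y,\ y\equiv y^0\ (Q)}W(a_0,y)\longrightarrow Q^{-n}\mathfrak S .$$

*Proof.* Write $W_p=\vartheta_p+h_p$, where $\vartheta_p$ equals $1$ if $k=0$, equals $1+\epsilon_{i,p}(a_0\rho(y))$ if $k=\mathbf e_i$, and is $0$ otherwise. By Lemma 5, $|h_p(y)|\le p^{|k|}\eta_p(k)$, where $\eta_p$ is independent of $a_0$ and satisfies $\eta_p(0)=0$ and $\sum_k\eta_p(k)\ll p^{-3/2}$.

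Expand the product over $p$. Let $q$ be the part of $y$ supported on the primes at which $h_p$ is chosen. This gives
$$W(a_0,y)=\sum_{y=qz}\vartheta^{(q)}(z)\prod_{p\mid\Pi(q)}h_p(qz).$$
Here $\vartheta^{(q)}$ is the function of Lemma 6 with $M=Q\operatorname{rad}\Pi(q)$, and with $s_i$ the squarefree integer in the square class of $\Delta_i(a_0\rho(q))$.

By Lemma 6(a), a given $q$ contributes
$$\ll_Q\Pi(Y)\prod_{p\mid\Pi(q)}p^{1/4}\eta_p(v_p(q))$$
to the sum over $y\le Y$. This is summable over $q$, which proves (a). It also allows us to take the limit in (b) term by term.

For fixed $q$, the factors $h_p(qz)$ depend only on $z$ modulo $M$. Also $\int_{\mathbb Z_p^n}\vartheta_p\,dy=(1-1/p)^n(1+n/p)$. By Lemma 6(b), the term $q$ has limit
$$Q^{-n}\prod_{p\mid\Pi(q)}\int_{v_p(y)=v_p(q)}h_p\,dy\ \prod_{p\nmid M}\int_{\mathbb Z_p^n}\vartheta_p\,dy .$$
The sum of these limits is $Q^{-n}\prod_{p\notin S}\int W_p\,dy$. Since $\rho$ maps $(\mathbb Z_p^\times)^n$ onto $A(\mathbb Z_p)$, Lemma 5 gives
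$$\int W_p\,dy=(1-1/p)^{n-r}\sum_k\tau_p(X_p(k))=(1-1/p)^b\,\tau_p(X(\mathbb Q_p)).\qquad∎$$

## 5. The averaged count

For $g\in G(\mathbb Q_v)$, let $J_v(g,x)$ be the continuous positive Jacobian defined by $\tau_v(gE)=\int_EJ_v(g,x)\,d\tau_v$. It equals $1$ for $g\in G(\mathbb Z_p)$ and $p\notin S$. Put $J=\prod J_v$. Then $G(\mathbb A)$ acts continuously on
$$\Omega=X(\mathbb A)\times\mathbb R_{>0}\qquad\text{by}\qquad g(x,t)=(gx,\ t/J(g,x)),$$
and this action preserves $\hat\tau=\tau\times dt$.

For $u\in U(\mathbb Q_v)$ we have $J_v(u,x)=H_v(x)/H_v(ux)$. So for $R\ge2$ the measure
$$\mu_R=\frac1{R(\log R)^{b-1}}\sum_{x\in X(\mathbb Q)\setminus Z}\delta_{(x,\,H(x)/R)}$$
is $U(\mathbb Q)$-invariant. Put
$$\bar\mu_R=\int_{U(\mathbb A)/U(\mathbb Q)}u_*\mu_R\,du .$$

**Proposition 8.** *For every smooth projective split spherical $X$, the measures $\bar\mu_R$ are uniformly bounded on compact sets and converge vaguely to $\alpha(X)\hat\tau$.*

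*Proof.* Put $L=\log R$. Subscripts $S$ denote products over $v\in S$. Since $S$ can be enlarged, it suffices to use test functions $\phi(x,t)=\varphi(x_S)\,g(\log t)/t$, with $\varphi$ continuous and $g\in C_c(\mathbb R)$.

The rational points of each level set of $\pi$ form one free $U(\mathbb Q)$-orbit. Unfolding turns their contribution into an integral over the adelic level set. Decompose this according to the multiplicities $v_p(y)$ at the primes $p\notin S$. We obtain
$$\bar\mu_R(\phi)=L^{1-b}\sum_{a_0\in A(\mathbb Z[1/S])}\ \sum_{y\in\mathbb N^n}\frac{W(a_0,y)}{\Pi(y)}\,\Psi\big(a_0\rho(y),\ m\cdot\log y-L\big), \tag{8}$$
where
$$\Psi(a,s)=\int_{\pi^{-1}(a)(\mathbb Q_S)}\varphi(x)\,g(s+\log H_S(x))\,H_S(x)^{-1}du .$$
Note that $\int\Psi\,d^\times a\,ds=\tau_S(\varphi)\int g$.

The linear map $\lambda\mapsto(\rho\lambda,m\cdot\lambda)$ has rank $r+1$. So the part of $[0,O(L)]^n$ that it sends into any ball of bounded radius is covered by $O(L^{b-1})$ unit cubes. By Proposition 7(a), the weights $W/\Pi(y)$ have total mass $O(1)$ on each unit cube in $\lambda=\log y$.

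*Step 1: the main term.* Suppose that $\varphi$ has compact support in $X^\circ(\mathbb Q_S)$. Then $\Psi$ is continuous with compact support, and only finitely many $a_0$ contribute to (8).

The affine space $\{\rho\lambda=0,\ m\cdot\lambda=1\}$ contains a point with all coordinates positive. So only $o(L^{b-1})$ of the relevant cubes meet the region $\min\lambda_i\le\sqrt L$.

On each of the other cubes, use Proposition 7(b) and the uniform continuity of $\Psi$. They let us replace the sum over $y$, with uniform error $o(1)$, by $\mathfrak S$ times the integral against $|d^\times y|$ on $\big(\mathbb R_{\ge1}\times\prod_{p\in S}\mathbb Z_p^\times\big)^n$.

To evaluate this integral, split $\mathbb G_m^n\cong A\times\mathbb G_m^b$. The translates of $A(\mathbb R)^\circ\times\prod_{p\in S}A(\mathbb Z_p)$ by the $a_0$ tile $A(\mathbb Q_S)$. At the finite places of $S$, the kernel contributes $\prod_{p\in S}(1-1/p)^b$. At the real place, the slice
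$$\{\lambda\ge0:\ \rho\lambda=v,\ m\cdot\lambda=L+s\}$$
has volume $(\alpha(X)+o(1))L^{b-1}$, uniformly for bounded $(v,s)$. Therefore
$$\bar\mu_R(\phi)\to\alpha(X)\,\mathfrak S\prod_{p\in S}(1-1/p)^b\ \tau_S(\varphi)\int g=\alpha(X)\hat\tau(\phi).$$

*Step 2: the remainder.* Fix a compact neighbourhood $\mathcal O$ of $1$ in $T(\mathbb Q_S)$. Its image $\mathcal O'$ is a neighbourhood of $1$ in $A(\mathbb Q_S)$. We claim that for open $E\subset X^\circ(\mathbb Q_S)$ and a compact interval $I$,
$$\bar\mu_R\{x_S\in E,\ \log t\in I\}\ll_{S,I}\tau_S(\mathcal OE). \tag{9}$$

Let $\Psi_{E,I}$ be $\Psi$ for $\varphi=1_E$ and $g=1_I$. Elements of $\mathcal O$ change $H_S$ and $du$ by bounded factors. So for a larger interval $I'$,
$$\Psi_{E,I}(a,s)\ll\int_{\mathcal O'}\int_{-1}^1\Psi_{\mathcal OE,I'}(a'a,s+s')\,ds'\,d^\times a' .$$
Insert this in (8) and exchange the sum and the integral. A point $(a,s)$ then receives the total weight of the pairs $(a_0,y)$ with
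$$a_0\rho(y)\in a\,\mathcal O'^{-1},\qquad|m\cdot\log y-L-s|\le1 .$$
There are $O(1)$ possible $a_0$. On the support of $\Psi_{\mathcal OE,I'}$, the variable $s$ is bounded above, because $H_S\gg1$. Since all $m_i\ge1$, this forces $\log y\in[0,O(L)]^n$. The total weight is thus $O(L^{b-1})$, which proves (9).

Taking $E=X^\circ(\mathbb Q_S)$ gives the uniform bound. If $E$ is the complement of a large compact subset of $X^\circ(\mathbb Q_S)$, then $\tau_S(\mathcal OE)$ is arbitrarily small. So Step 1 extends to all continuous $\varphi$. ∎

**Proof of Theorem 1(a).** The quotient $U(\mathbb A)/U(\mathbb Q)$ is compact. So we can choose representatives $u$ with $C^{-1}\le J(u,x)\le C$ for all $x$. The mass that either of $\mu_R,\bar\mu_R$ gives to $\{t_1\le t\le t_2\}$ is then at most the mass that the other gives to $\{t_1/C\le t\le Ct_2\}$.

Proposition 8 now gives the lower bound. It also gives the upper bound on each dyadic range of heights. Since $H$ is bounded below on $X^\circ(\mathbb Q)$, summing over these ranges finishes the proof. ∎

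## 6. Equidistribution along the level sets

We now assume (S) and remove the average over $U$.

### 6.1. A local symmetry

Let $\alpha$ be a simple root of $U$. For $x\in X^\circ$, let $\bar\zeta(x)$ be the arithmetic mean of the points of $\Sigma(x)$. Then
$$\bar\zeta(ux)=\bar\zeta(x)+\ell_\alpha(u)\qquad(u\in U).$$

For a large prime $p$, let $Y_p$ be the set of points of $X_\alpha(\mathbb Z_p)$ that meet $X_\alpha\setminus X^\circ$ with multiplicity one. Equivalently, one point $\zeta_1$ of $\Sigma(x)$ has valuation $-1$, and the other, if there is one, lies in $\mathbb Z_p$. By Lang–Weil, $\tau_p(Y_p)\gg1/p$. The function $H_p$ is constant on $Y_p$; in type T this uses (2).

For $a\in A(\mathbb Q_p)$ and $\beta\in\mathbb Q_p/\mathbb Z_p$, put
$$Y_p(a,\beta)=\{x\in Y_p:\pi(x)=a,\ \bar\zeta(x)\in\beta\}.$$
This compact set is a union of finitely many $U(\mathbb Z_p)$-orbits. Let $n_p(a,\beta)$ be their number.

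**Lemma 9.** *For almost all $a$, we have $n_p(a,\beta)=n_p(a,-\beta)$.*

*Proof.* For $x\in Y_p$ we define $g\in\mathrm{SL}_2(\mathbb Z_p)$ depending only on $\Sigma(x)$. If $\Sigma(x)=\{\zeta_1\}$, take
$$g=\begin{pmatrix}-1&0\\2/\zeta_1&-1\end{pmatrix}.$$
If $\Sigma(x)=\{\zeta_1,\zeta_2\}$, put $\varpi=(\zeta_1-\zeta_2)^{-1}\in p\mathbb Z_p$ and take
$$g=\begin{pmatrix}1&-\zeta_2\\0&1\end{pmatrix}\begin{pmatrix}\varpi&-1\\1-\varpi^2&\varpi\end{pmatrix}\begin{pmatrix}1&-\zeta_2\\0&1\end{pmatrix}.$$
In both cases a direct calculation gives $g\Sigma(x)=-\Sigma(x)$ and $\prod_j(c\zeta_j+d)=1$. By (1) and (S), the map $\iota(x)=gx$ satisfies
$$\pi\circ\iota=\pi,\qquad\bar\zeta\circ\iota=-\bar\zeta .$$

Since $\Sigma$ is smooth over $\mathbb Z_p$, the measure $\tau_p$ on $X_\alpha(\mathbb Z_p)$ is the integral of the canonical measures on the fibres of $\Sigma$ against the canonical measure on the base. The map $\iota$ covers the automorphism $\Sigma\mapsto-\Sigma$ of the base, and it is a $\mathbb Z_p$-isomorphism on each fibre. So $\iota$ is a measure-preserving bijection of $Y_p$.

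Finally, the image under $\pi$ of the restriction of $\tau_p$ to $Y_p\cap\{\bar\zeta\in\beta\}$ has density $H_p^{-1}n_p(a,\beta)$. The lemma follows. ∎

### 6.2. Invariant functions

**Proposition 10.** *Every $U(\mathbb Q)$-invariant function in $L^\infty(\Omega,\hat\tau)$ is $U(\mathbb A)$-invariant.*

*Proof.* Let $\mathcal M$ be the group of elements of $U(\mathbb A)$ that fix all such functions. It is closed, contains $U(\mathbb Q)$, and is normalised by $B(\mathbb Q)$. Suppose that $\mathcal M\ne U(\mathbb A)$.

*Step 1: reduction to a simple root.* The image of $\mathcal M$ in $U^{\rm ab}(\mathbb A)$ is not dense. Otherwise its iterated commutators would generate a dense subgroup of each quotient of the lower central series, and the closed group $\mathcal M$ would be everything.

Let $\psi=\prod\psi_v$ be the standard character of $\mathbb A/\mathbb Q$. The $\ell\in\operatorname{Hom}_{\mathbb Q}(U,\mathbb G_a)$ with $\psi(\ell(\mathcal M))=1$ therefore form a nonzero $B(\mathbb Q)$-stable group. By unipotence, this group contains a nonzero $N$-fixed element. Such an element is a combination of the $\ell_\alpha$, with $\alpha$ a simple root of $U$. Applying an integer polynomial in a suitable element of $T(\mathbb Q)$ isolates one term. Thus
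$$\psi(\xi\ell_\alpha(\mathcal M))=1\qquad\text{for some such $\alpha$ and some }\xi\in\mathbb Q^\times. \tag{10}$$
We shall construct an element of $\mathcal M$ that violates (10). Below, $p$ runs over large primes.

*Step 2: rational elements that realise the symmetry.* Call $\beta$ *good* if $\operatorname{Re}\psi_p(2\xi\beta)\le1/2$. On $Y_p$, the distribution of $\bar\zeta$ modulo $\mathbb Z_p$ is supported on classes of order $p$. It is invariant under multiplication by squares of units, by the action of $\alpha^\vee(\mathbb Z_p^\times)$. By the Gauss sum estimate, $\psi_p(2\xi\bar\zeta)$ has mean $O(p^{-1/2})$. So $\bar\zeta$ is good on a subset of $Y_p$ of measure $\gg1/p$.

Fix a compact set $C=C^{-1}\subset U(\mathbb R)$ with $U(\mathbb Z)C=U(\mathbb R)$, and put $\Gamma_p=U(\mathbb Z[1/p])\cap C$. By strong approximation, each coset $U(\mathbb Z_p)u\subset U(\mathbb Q_p)$ contains at least one and at most $C_0$ elements of $\Gamma_p$, where $C_0$ is independent of $p$.

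For $\gamma\in\Gamma_p$, put $\kappa_p(x,\gamma)=1/n_p(a,\beta)$ if
$$x\in Y_p(a,\beta),\qquad\gamma x\in Y_p(a,-\beta),\qquad\beta\text{ is good},$$
and put $\kappa_p(x,\gamma)=0$ otherwise. By Lemma 9, for almost all $x$,
$$\sum_\gamma\kappa_p(x,\gamma)\le C_0,\qquad\sum_\gamma\kappa_p(\gamma^{-1}x,\gamma)\le C_0 . \tag{11}$$
The first sum is at least $1$ when $x\in Y_p$ and $\bar\zeta(x)$ is good. Hence
$$\sum_p\sum_{\gamma\in\Gamma_p}\int\kappa_p(x,\gamma)\,d\tau_p=\infty . \tag{12}$$

Let $\gamma^{(p)}\in U(\mathbb A)$ be $\gamma$ with its $p$-component replaced by $1$. If $\kappa_p(x,\gamma)\ne0$, then $J_p(\gamma,x)=1$ and $\ell_\alpha(\gamma)\equiv-2\beta$ modulo $\mathbb Z_p$. Since $\psi$ is trivial on $\mathbb Q$, the element $\gamma^{(p)}$ then lies in the compact set
$$\mathcal K=\{u\in C\times U(\hat{\mathbb Z}):\operatorname{Re}\psi(\xi\ell_\alpha(u))\le1/2\}.$$
By compactness there is $u_0\in\mathcal K$ with the following property. For every neighbourhood $\mathcal V$ of $u_0$, the sum (12) still diverges when restricted to $\gamma^{(p)}\in\mathcal V$.

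*Step 3: $u_0\in\mathcal M$.* Let $w\in L^\infty(\Omega,\hat\tau)$ be $U(\mathbb Q)$-invariant. Let $\phi\in C_c(\Omega)$ depend only on $t$ and finitely many $x_v$, and let $\varepsilon>0$. Choose $\mathcal V$ so that $|\phi\circ u-\phi\circ u_0|\le\varepsilon$ for $u\in\mathcal V\cap\mathcal K$. These functions are all supported in a fixed compact range of $t$. Put
$$k_p(x)=\sum_{\gamma^{(p)}\in\mathcal V}\kappa_p(x_p,\gamma),\qquad k'_p(x)=\sum_{\gamma^{(p)}\in\mathcal V}\kappa_p(\gamma^{-1}x_p,\gamma).$$
These two functions have the same mean $\sigma_p$ for the probability measure proportional to $\tau$, and $\sum\sigma_p=\infty$.

In the term $\gamma$ of $\int w\phi\,k_p'\,d\hat\tau$, change variables by $\gamma$. This preserves $w$ and $\hat\tau$. Where $\kappa_p(x_p,\gamma)\ne0$ we have $\phi\circ\gamma=\phi\circ\gamma^{(p)}$, because $J_p=1$ there and $\phi$ does not involve $x_p$ for large $p$. Therefore
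$$\int w\,\phi\,k'_p\,d\hat\tau=\int w\,(\phi\circ u_0)\,k_p\,d\hat\tau+O_{w,\phi}(\varepsilon\sigma_p). \tag{13}$$

Since $\tau$ is a product measure, the $k_p$ are independent. By (11), the variance of $k_p$ is at most $C_0\sigma_p$. As in Turán's variance argument, it follows that
$$\sum_{p\le p_1}k_p\Big/\sum_{p\le p_1}\sigma_p\longrightarrow1\quad\text{in }L^2(\tau)\text{ as }p_1\to\infty .$$
The same holds for the $k_p'$. Sum (13) over $p\le p_1$, divide by $\sum\sigma_p$, and let $p_1\to\infty$ and then $\varepsilon\to0$. We obtain
$$\int w\phi\,d\hat\tau=\int w\,(\phi\circ u_0)\,d\hat\tau .$$
Such $\phi$ are dense in $L^1(\hat\tau)$, so $u_0$ fixes $w$. Thus $u_0\in\mathcal M\cap\mathcal K$, contradicting (10). ∎

### 6.3. Proof of Theorem 1(b)

By Theorem 1(a), the $\mu_R$ are uniformly bounded on compact sets. Let $\nu$ be a vague limit point as $R\to\infty$. It is $U(\mathbb Q)$-invariant.

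Choose a central series $U=U_0\supset\dots\supset U_d=1$ over $\mathbb Q$ with quotients $\mathbb G_a$, and put
$$\nu_j=\int_{U_j(\mathbb A)/U_j(\mathbb Q)}u_*\nu\,du .$$
This measure is invariant under $U_j(\mathbb A)U(\mathbb Q)$. By Proposition 8 and dominated convergence, $\nu_0=\alpha(X)\hat\tau$.

Suppose that $\nu_j=\alpha(X)\hat\tau$. Let $\chi$ be a nontrivial character of the compact group $\mathcal C=U_j(\mathbb A)/U_j(\mathbb Q)U_{j+1}(\mathbb A)$, and put
$$\nu^\chi=\int_{\mathcal C}\bar\chi(u)\,u_*\nu_{j+1}\,du .$$
Then $|\nu^\chi|\le\nu_j$, so $\nu^\chi=w\hat\tau$ with $w\in L^\infty$. Since $U_j/U_{j+1}$ is central in $U/U_{j+1}$, the function $w$ is $U(\mathbb Q)$-invariant. By Proposition 10, it is $U(\mathbb A)$-invariant. But $U_j(\mathbb A)$ acts on $\nu^\chi$ through $\chi$, so $\nu^\chi=0$.

All nonconstant Fourier coefficients of the continuous map $u\mapsto u_*\nu_{j+1}$ therefore vanish, and $\nu_{j+1}=\nu_j$. By induction, $\nu=\alpha(X)\hat\tau$.

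Thus $\mu_R\to\alpha(X)\hat\tau$ vaguely. By Theorem 1(a), $\limsup\mu_R\{t\le\varepsilon\}\ll\varepsilon$. We may therefore test against $\varphi(x)1_{(0,1]}(t)$, which gives the theorem. ∎

## 7. Proof of Corollary 2

*Symmetric varieties.* We check (S) over $\overline{\mathbb Q}$. Let $x\in X^\circ$ be fixed by $(G^\theta)^\circ$. Every Borel subgroup contains a $\theta$-stable maximal torus. After translating $x$ by an element of $B$, we may assume that $T$ is $\theta$-stable.

Let $\alpha$ be of type T. It is trivial on $(T^\theta)^\circ\subset B_x$, so $\theta\alpha=-\alpha$. Hence $\theta$ preserves the image of the corresponding $\mathrm{SL}_2$ and fixes a one-dimensional torus in it.

An element $g$ of the corresponding torus of $\mathrm{SL}_2$ fixes $x$, $\zeta_1$ and $\zeta_2$. So $c\zeta_1+d$ and $c\zeta_2+d$ are its eigenvalues $t$ and $t^{-1}$. By (1), the two orders of $F_\chi$ agree. This proves (S).

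*Cases 2 and 3.* For a compactification of a reductive group $G_0$, take $G=G_0\times G_0$ with opposite Borel subgroups in the two factors. Then $\Lambda=\{(\chi,-\chi)\}$ contains no nonzero multiple of a simple root. In the horospherical case, some $x\in X^\circ$ is fixed by all the negative root groups, and a nontrivial unipotent group of Möbius maps preserves no two-point set.

In both cases, therefore, only type U occurs. So (S) is vacuous and $I_0=\emptyset$. The variety is also automatically split. Each colour is the only one moved by some simple root, and a $G$-stable prime divisor is determined by its cocharacter $\rho_i$ [Ti].

It remains to include the rational points of the open $G$-orbit outside $X^\circ$. This orbit is covered by finitely many translates $gX^\circ$ with $g\in G(\mathbb Q)$. Apply Theorem 1(b) with the Borel subgroup $gBg^{-1}$. The rational points of $gX^\circ\setminus X^\circ$ lie in a closed $\tau$-null set, so they contribute $o(R(\log R)^{b-1})$. ∎
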